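# Weakly self-avoiding walk in dimensions four and higher, by induction on the memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short and complete proof of the theorem of Brydges and Slade that the critical two-point function of the continuous-time weakly self-avoiding walk on $\mathbb Z^d$, $d\ge4$, is asymptotic to a multiple of $|x|^{-(d-2)}$. The proof works directly with paths and lengthens the memory of the interaction one scale at a time.

**Mathematics Subject Classification.** Primary 82B41; Secondary 60K35.

**Keywords.** Self-avoiding walk, Edwards model, finite memory, transfer operator.

## 1. Introduction

This paper contains a new proof of the main theorem of [7], for all $d\ge4$ at once. It uses no functional integral, supersymmetry, covariance decomposition, stable manifold or lace expansion. The only outside inputs are standard estimates for simple random walk and the perturbation theory of a simple eigenvalue.

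The argument outlined in [7] is a renormalisation group analysis of a supersymmetric field theory. It was completed for $d=4$ in [2], which rests on [3] and on the five papers [4]. We know of no other proof in that dimension. Those papers also give a rate of convergence and the logarithmic correction to the susceptibility, which are not part of the theorem of [7] and which we do not obtain.

Related four-dimensional models are treated in [6, 11]. For $d>4$ the theorem follows from the continuous-time lace expansion [5]. Recent simpler approaches to high dimensions, such as [10, 15], do not reach $d=4$.

### 1.1. Background

A walk has *memory* $\tau$ if a self-intersection is penalised only when the two visits are at most $\tau$ apart in time. Such walks are a classical approximation to self-avoiding walk [13, 16], and induction on the memory was combined with the lace expansion in [8]. Renormalisation along the chain is an idea from polymer physics [9, 1], as is Flory's observation that a swollen chain meets itself less often. Our treatment of a fixed memory is Nagaev's spectral method [18], with a weight function as in the theory of Markov chains [17].

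With memory $\tau$, the partition function at large time $T$ behaves like $Z_\tau e^{-\mu_\tau T}$, and the mean-square displacement like $D_\tau T$. The amplitude of the critical two-point function is then proportional to $Z_\tau/D_\tau$, so the problem is to show that this ratio converges. Two observations do this.

First, in a stretch of length comparable to $\tau$, the expected penalty from loops longer than $\tau$ is of order $g\tau^2(D_\tau\tau)^{-d/2}\lesssim g/D_\tau^2$. As long as $D_\tau$ is bounded below, this first moment bound lets us lengthen the memory and keep Gaussian estimates.

Second, a loop takes time but produces no displacement. Consequently, suppressing loops increases $Z_\tau$ and $D_\tau$ by the same factor, to first order. If $\lambda_j$ is the effective coupling at step $j$, then $\log D$ grows at least like $\sum_j\lambda_j$, while $\log(Z/D)$ changes by at most $\lambda_j$ times a positive power of $g/D^2$. The total change is therefore bounded by a multiple of
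$$\sum_j\lambda_j\exp\Big(-c\sum_{i<j}\lambda_i\Big),$$
and this is finite for *every* bounded nonnegative sequence. We never need to compute the flow of the coupling constant.

### 1.2. The model and the main result

Let $X$ be the simple random walk on $\mathbb Z^d$ that starts at $0$ and jumps at rate $1$. For $g\ge0$ set
$$c_T(x)=E\Big[\exp\Big(-g\int_0^T\!\!\int_0^T 1_{X_s=X_t}\,ds\,dt\Big)1_{X_T=x}\Big],\qquad G_{g,\nu}(x)=\int_0^\infty c_T(x)e^{-\nu T}dT .$$
The two-point function between $a$ and $b$ is $G_{g,\nu}(b-a)$. The critical value is $\nu_c(g)=\inf\{\nu:\sum_xG_{g,\nu}(x)<\infty\}$.

**Theorem 1.1.** *For each $d\ge4$ there is a $g_{\max}>0$ with the following property. If $0\le g\le g_{\max}$, then for some $c_g\in(0,\infty)$,*
$$G_{g,\nu_c(g)}(x)=c_g|x|^{-(d-2)}(1+o(1))\qquad(|x|\to\infty).$$

The case $g=0$ is classical [14], so we assume $g>0$. Until Section 7, the constants $C,c>0$ and those in $O(\cdot)$ depend only on $d$.

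## 2. Finite memory approximation

In this section we introduce the walks with finite memory and formulate the induction hypothesis.

### 2.1. Paths and memory

Let $\Omega_t$ be the set of paths of duration $t$ starting at $0$, and $P_t$ the law of the walk on $\Omega_t$. We write $\pi[F]$ for $\int F\,d\pi$. A piece of a path is always translated to start at the origin at time $0$. The endpoint of $\omega$ is $x_\omega$, concatenation is $\alpha\beta$, and $\omega^*$ is the path with the same increments in reverse order. For $\omega\in\Omega_T$ let
$$U^\tau(\omega)=\exp\Big(-2g\iint_{0<t-s\le\tau}1_{\omega(s)=\omega(t)}\,ds\,dt\Big),\qquad W_T^\tau=U^\tau P_T,\qquad c_T^\tau(x)=W^\tau_T(X_T=x).$$
Then $W^\tau_T$ is invariant under $*$, decreases in $\tau$, and $c_T=c_T^T=c_T^\infty$. Differentiation in the memory gives
$$U^{\sigma_1}-U^{\sigma_2}=2g\int_{\sigma_1}^{\sigma_2}d\sigma\int_0^{T-\sigma}ds\;1_{X_s=X_{s+\sigma}}U^\sigma\qquad(\sigma_1\le\sigma_2\le T).\tag{2.1}$$

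For $k\in\mathbb C^d$ write $\hat F(k)=\sum_xe^{k\cdot x}F(x)$. The transition probability $p_t$ of the walk has $\hat p_t=e^{t\phi}$, where $\phi(k)=d^{-1}\sum_i(\cosh k_i-1)$. Fourier inversion on a shifted contour gives, for each $a>0$ and all $t\ge\frac14$,
$$p_t(x)+\sqrt t\,|\nabla p_t(x)|+t|\partial_tp_t(x)|\le C_at^{-d/2}e^{-a|x|/\sqrt t}.\tag{2.2}$$
We also use the local limit theorem [14]: $t^{d/2}p_t(x)-(d/2\pi)^{d/2}e^{-d|x|^2/2t}\to0$, uniformly in $x$, as $t\to\infty$.

### 2.2. Beads and links

Fix $\tau\ge1$. *Data* for $\tau$ consist of numbers $\mu\in\mathbb R$ and $D,z>0$, and a measurable function $H:\Omega_\tau\to(0,\infty)$. A function on $\Omega_\tau$ is applied to a longer path by evaluating it on the last $\tau$ units of time. An *end weight* $b$ is either $H$ or the constant $1/z$. For $t\ge\tau$, and paths $\alpha,\beta$ of duration at least $\tau$, define
$$\pi_t^{b,b'}(d\omega)=e^{\mu t}\,b(\omega^*)\,b'(\omega)\,W_t^\tau(d\omega),$$
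$$q_t(\alpha,x,\beta)=\frac{e^{\mu t}}{H(\alpha)H(\beta^*)}\,P_t\Big[\frac{U^\tau(\alpha X\beta)}{U^\tau(\alpha)U^\tau(\beta)}1_{X_t=x}\Big].$$
The kernel $q_t$ depends only on the last $\tau$ units of $\alpha$ and the first $\tau$ units of $\beta$. It satisfies $q_t(\alpha,x,\beta)=q_t(\beta^*,x,\alpha^*)$.

Divide $[0,T]$ into an odd number of intervals, each of length at least $\tau$, and call them alternately *beads* and *links*. Only neighbouring intervals interact. Hence, under $\pi_T^{b,b'}$, the paths $\alpha_i$ on the beads and the displacements $x_i$ across the links have joint distribution
$$\pi^{b,H}(d\alpha_0)\,q(\alpha_0,x_1,\alpha_1)\,\pi^{H,H}(d\alpha_1)\cdots q(\alpha_{n-1},x_n,\alpha_n)\,\pi^{H,b'}(d\alpha_n),\tag{2.3}$$
with the appropriate lengths as subscripts. We refer to an application of (2.3) as *cutting*.

### 2.3. The induction hypothesis

By (2.2) we can fix $A=A(d)$ such that
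$$p_t(x)\le\tfrac12Ar^{-d}e^{-4|x|/r},\qquad\sum_xp_t(x)e^{4|x|/r}\le\tfrac12A\qquad(r\ge1,\ r^2\le t\le3r^2).\tag{2.4}$$
A second constant $B=B(d)\ge1$ will be fixed in Section 4.

**Definition 2.1.** The memory $\tau$ is *$\epsilon$-regular* with data $(\mu,D,z,H)$ if $r=\sqrt{D\tau}\ge1$ and the following hold for all end weights $b,b'$.

- **(R1)** For $\tau\le t\le3\tau$, we have $q_t(\alpha,x,\beta)\le Ar^{-d}e^{-4|x|/r}$ for all $\alpha,x,\beta$, and $\pi_t^{b,b'}[e^{4|X_t|/r}]\le A$.
- **(R2)** Each of the following is at most $\epsilon^4$:
$$\sum_x\big|\pi_\tau^{b,H}(X_\tau=x)-p_{D\tau}(x)\big|,\qquad\iint\sum_x|q_\tau(\alpha,x,\beta)-p_{D\tau}(x)|\,\pi_\tau^{b,H}(d\alpha)\,\pi_\tau^{H,H}(d\beta).$$
- **(R3)** For $0\le s\le t-\tau$ and $t\le T\le7\tau$, we have $\pi_T^{b,b'}(X_s=X_t)\le Br^{-d}$.

The upper bound on $q$ is uniform in the neighbouring beads, but closeness to simple random walk is required only on average. On paths of bounded duration $U^1=1-O(g)$. Hence $\tau=1$ is $O(g^{1/4})$-regular with data $(0,1,1,1)$.

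## 3. Gaussian approximation

We next show that a walk with regular memory is Gaussian at long times. This section does not use (R3), and its constants do not depend on $B$.

We need the following case of analytic perturbation theory [12, Chapter VII]. Let $S^0(k)$ be a bounded analytic family of rank one operators whose nonzero eigenvalue is bounded away from $0$. Let $S(k)$ be analytic, with $\|S-S^0\|=O(\epsilon)$ and $\epsilon$ small. Then $S$ has a simple eigenvalue and a spectral projection $\mathcal P$, both analytic and within $O(\epsilon)$ of those of $S^0$, and $\|S(1-\mathcal P)\|=O(\epsilon)$.

**Proposition 3.1.** *There is an $\epsilon_0>0$ such that the following holds when $\tau$ is $\epsilon$-regular with $\epsilon\le\epsilon_0$. There exist $\mu_\tau(k)$, $z_\tau(k)$ and $f_k:\Omega_\tau\to\mathbb C$, analytic in $|k|<1/r$, with $|f_k|\le C$, $f_0\ge0$, and*
$$\tau|\mu_\tau(k)-\mu+D\phi(k)|+|z_\tau(k)/z-1|\le C\epsilon,\tag{3.1}$$
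$$W_t^\tau[e^{k\cdot X_t}]=z_\tau(k)^2e^{-t\mu_\tau(k)}\big(1+O(\epsilon e^{-t/\tau})\big)\qquad(t\ge7\tau),\tag{3.2}$$
$$P_t\Big[e^{k\cdot X_t}\frac{U^\tau(X\beta)}{U^\tau(\beta)}\Big]=z_\tau(k)e^{-t\mu_\tau(k)}H(\beta^*)\big(f_k(\beta^*)+O(\epsilon e^{-t/\tau})\big)\qquad(t\ge6\tau).\tag{3.3}$$

*Proof.* Let $\pi=\pi_\tau^{H,H}$. For $|\mathrm{Re}\,k|\le1/r$ and $t\ge2\tau$ define
$$(S_tF)(\alpha)=\int\hat q_{t-\tau}(\alpha,k,\beta)\,e^{k\cdot x_\beta}F(\beta)\,\pi(d\beta).$$
Cutting gives $S_tS_{t'}=S_{t+t'}$. By (R1), for $t\le4\tau$ the operator $S_t$ maps $L^2(\pi)$ to the bounded functions, with norm at most $C$.

Let $S^0F$ be the constant $\hat p_{D\tau}(k)\,\pi[e^{k\cdot X_\tau}F]$. By (R1) and Cauchy–Schwarz, $|\hat q_\tau-\hat p_{D\tau}|^4\le C\sum_x|q_\tau-p_{D\tau}|$. By (R2) and Cauchy–Schwarz again, the Hilbert–Schmidt norm satisfies
$$\|S_{2\tau}-S^0\|_{L^2(\pi)\to L^2(\pi_\tau^{b,H})}\le C\epsilon.\tag{3.4}$$
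Similarly, $\pi_\tau^{b,H}[e^{k\cdot X_\tau}]=\hat p_{D\tau}(k)+O(\epsilon)$.

Now let $|k|<1/r$, so that $|D\tau\phi(k)|\le\frac14$. Then $S_{2\tau}$ has a simple eigenvalue $e^{2\tau\theta(k)}$, with $\theta$ analytic and $\tau|\theta-D\phi|\le C\epsilon$. Its projection satisfies $\mathcal P1=1+O(\epsilon)$ in $L^2(\pi)$. At $k=0$ the eigenvalue is positive and $\mathcal P1\ge0$, because $S_{2\tau}$ preserves positivity.

Every $S_t$ commutes with $S_{2\tau}$, so it acts on the range of $\mathcal P$ by a scalar. This scalar is multiplicative and measurable in $t$, analytic in $k$, and positive at $k=0$. It therefore equals $e^{t\theta(k)}$.

By reversal symmetry, $S_t$ is symmetric for the bilinear form $(F,F')=\pi[F(X^*)e^{k\cdot X_\tau}F'(X)]$. Since $(\mathcal P1,\mathcal P1)=(1,\mathcal P1)=e^{\tau\theta}+O(\epsilon)$, we can choose $f_k=(1+O(\epsilon))\mathcal P1$, analytically in $k$, with $(f_k,f_k)=e^{\tau\theta}$. Then $\mathcal PF=e^{-\tau\theta}(f_k,F)f_k$. The identity $f_k=e^{-2\tau\theta}S_{2\tau}f_k$ defines $f_k$ everywhere and shows that $|f_k|\le C$. Together with (3.4), it also gives $f_k=1+O(\epsilon)$ in $L^2(\pi_\tau^{1/z,H})$.

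For $t\ge5\tau$ write $\hat q_t(\cdot,k,\beta)=S_{t'}S_{2\tau}^n\hat q_\tau(\cdot,k,\beta)$, with $2\tau\le t'\le4\tau$ and $n\ge1$. We have $(f_k,\hat q_\tau(\cdot,k,\beta))=e^{2\tau\theta}f_k(\beta^*)$ and $\|S_{2\tau}^n(1-\mathcal P)\|\le(C\epsilon)^n$. Hence, uniformly in $\alpha,\beta$,
$$\hat q_t(\alpha,k,\beta)=e^{t\theta(k)}\big(f_k(\alpha)f_k(\beta^*)+O(\epsilon e^{-t/\tau})\big).\tag{3.5}$$
Set $\mu_\tau(k)=\mu-\theta(k)$ and $z_\tau(k)=ze^{-\tau\theta(k)}\pi_\tau^{1/z,H}[e^{k\cdot X_\tau}f_k]$. These obey (3.1). Cutting off a bead of length $\tau$ at each free end and inserting (3.5) gives (3.2) and (3.3). ∎

By (3.2), the functions $\mu_\tau(k)$ and $z_\tau(k)^2$ do not depend on the data, and they have the symmetries of the lattice. We define
$$\mu_\tau=\mu_\tau(0),\quad z_\tau=z_\tau(0),\quad Z_\tau=z_\tau^2,\quad D_\tau=-\Delta_k\mu_\tau(0),\quad f=f_0,\quad h=fH .$$
Symmetry, (3.1) and Cauchy's estimates give $D_\tau=D(1+O(\epsilon))$ and
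$$\tau|\mu_\tau(k)-\mu_\tau+D_\tau\phi(k)|\le C\epsilon r^3|k|^3,\qquad|f_k-f|+|z_\tau(k)/z_\tau-1|\le Cr|k|.\tag{3.6}$$

*From now on, $\pi$ and $q$ are formed with the exact values $\mu_\tau,z_\tau$ in place of $\mu,z$.* This changes (R1) and (R3) only by factors $1+O(\epsilon)$. We also admit as an end weight any function $b$ on $\Omega_\tau$ with $0\le b\le CH$. Let
$$R_t=\sqrt{D_\tau t},\qquad R=R_\tau\ge\tfrac12,\qquad\psi_t(x)=R_t^{-d}e^{-8|x|/R_t},\qquad\langle b\rangle=\pi_\tau^{b,h}[1].$$
The normalisations in the last proof say that $\langle h\rangle=\langle1/z_\tau\rangle=1$.

**Proposition 3.2.** *Let $\tau$ be $\epsilon_0$-regular, with $\epsilon_0$ small enough. For all $t\ge\tau$,*
$$q_t(\alpha,x,\beta)\le CR_t^{-d}e^{-3|x|/R_t},\qquad\pi_t^{b,b'}[e^{2|X_t|/R_t}]\le C.\tag{3.7}$$
*There is an $n_0=n_0(d)$ such that for $t\ge n_0\tau$,*
$$q_t(\alpha,x,\beta)=f(\alpha)f(\beta^*)\,p_{D_\tau t}(x)+O\big(\sqrt{\tau/t}\,\psi_t(x)\big),\tag{3.8}$$
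$$\pi_t^{b,b'}(X_t=x)=\langle b\rangle\langle b'\rangle\,p_{D_\tau t}(x)+O\big(\sqrt{\tau/t}\,\psi_t(x)\big).\tag{3.9}$$

*Proof.* For (3.8), use Fourier inversion along $k=\kappa+i\xi$, $\xi\in[-\pi,\pi]^d$, where $\kappa$ has length $8/R_t$ and points in the direction of $x$. It suffices to bound the $\xi$-integral of $|\hat q_t-f(\alpha)f(\beta^*)\hat p_{D_\tau t}|$ by $C\sqrt{\tau/t}\,R_t^{-d}$. Note that $\mathrm{Re}\,\phi(k)\le C|\kappa|^2-c|\xi|^2$, and that $r|\kappa|$ is small when $n_0$ is large.

For $|\xi|\le1/(2r)$, (3.5) and (3.6) bound the integrand by $C(r|k|+e^{-t/\tau})e^{-cR_t^2|\xi|^2}$, which suffices.

For $|\xi|\ge1/(2r)$, (3.4) gives $\|S_{2\tau}\|\le1-c$ on $L^2(\pi)$, if $n_0$ is large and $\epsilon_0$ is small. Write $t=t'+2(n+1)\tau$ with $\tau\le t'\le3\tau$. Then
$$|\hat q_t(\alpha,k,\beta)|\le(1-c)^n\,\|\hat q_{t'}(\alpha,k,\cdot)e^{\kappa\cdot X_\tau}\|_{L^2(\pi)}\,\|\hat q_\tau(\cdot,k,\beta)\|_{L^2(\pi)} .$$
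By Cauchy–Schwarz, Parseval's identity and (R1), the $\xi$-integral of this is at most $Cr^{-d}e^{-ct/\tau}$. The same bound holds for $\hat p_{D_\tau t}$ on this region. This proves (3.8).

To obtain (3.9), increase $n_0$ by $2$, cut off a bead of length $\tau$ at each end, and apply (3.8), (2.2) and (R1).

The first bound in (3.7) follows from (3.8) when $t\ge n_0\tau$. Otherwise it follows by cutting into a bounded number of pieces covered by (R1). The second bound is (R1) when $t\le3\tau$, and otherwise follows from the first by cutting off two end beads. ∎

## 4. The inductive step

We now lengthen the memory. Throughout Sections 4, 5 and 6.1, $\tau$ is $\epsilon_0$-regular and we set
$$M=(D_\tau^2/g)^{1/(5d)},\qquad\eta=M^{-1/8},\qquad H'=h+\eta H .$$
We assume that $M$ exceeds a sufficiently large constant $M_*(d)$. Since $d\ge4$ and $R\ge\frac12$,
$$gt^2R_t^{-d}\le CgD_\tau^{-2}=CM^{-5d}\qquad(t\ge\tau).\tag{4.1}$$

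The term $\eta H$ in the new weight keeps the errors uniformly small on those beads where $h$ is unusually small. It costs little on average.

**Proposition 4.1.** *Every $\sigma\in[M\tau,M^3\tau]$ is $M^{-1/40}$-regular with data $(\mu_\tau,D_\tau,z_\tau,H')$.*

*Proof.* Let $\pi',q'$ be formed with memory $\sigma$ and these data, so that $r'=R_\sigma\ge1$. Let $b,b'\in\{H',1/z_\tau\}$. Because the interaction is repulsive,
$$\pi_t'^{\,b,b'}\le\pi_t^{b,b'},\qquad q_t'\le\tilde q_t:=\frac{q_t}{(f(\alpha)+\eta)(f(\beta^*)+\eta)} .$$

*(R1).* For $\sigma\le t\le3\sigma$, (3.8) and (3.9) give
$$\tilde q_t\le p_{D_\tau t}+CM^{-1/4}\psi_t,\qquad\pi_t^{b,b'}(X_t=x)=(1+O(\eta))p_{D_\tau t}(x)+O(M^{-1/2}\psi_t(x)).\tag{4.2}$$
Since $\psi_t(x)\le R_\sigma^{-d}e^{-4.5|x|/R_\sigma}$, (R1) follows from (2.4) for large $M$.

*(R3).* If $t-s\ge3\tau$, cut with the single link $[s+\tau,t-\tau]$. The event $X_s=X_t$ determines the displacement across this link, so (3.7) gives
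$$\pi_T^{b,b'}(X_s=X_t)\le CR_{t-s}^{-d}.$$
The constant here does not depend on $B$. We take $B$ to be the larger of this constant and $1$, and (R3) for $\sigma$ follows.

*(R2).* If $\tau\le t-s<3\tau$, make $[s,t]$ a bead, extended to any end of $[0,T]$ that lies within $2\tau$ of it. Its length is at most $7\tau$, and each remaining side can be cut into a link and a bead. By (R3) for $\tau$ and (3.7), we conclude that $\pi_T^{b,b'}(X_s=X_t)\le CR^{-d}$ whenever $t-s\ge\tau$. Thus, for $T\le3\sigma$,
$$\pi_T^{b,b'}[1-U^\sigma/U^\tau]\le2g\iint_{t-s>\tau}\pi_T^{b,b'}(X_s=X_t)\,ds\,dt\le Cg\sigma^2R^{-d}\le CM^{6-5d}.\tag{4.3}$$
Together with (4.2), this bounds the first quantity in (R2) by $C\eta$.

In the second quantity, replacing $q'_\sigma$ by $\tilde q_\sigma$ causes an error of at most $\pi_{3\sigma}^{b,H'}[1-U^\sigma/U^\tau]$, which (4.3) controls. What remains is at most
$$\iint\sum_x\big|q_\sigma-(f(\alpha)+\eta)(f(\beta^*)+\eta)p_{D_\tau\sigma}\big|\,\pi_\sigma^{b,H}(d\alpha)\,\pi_\sigma^{H,H'}(d\beta)\le C\eta,$$
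by (3.7) and (3.8). Finally, $C\eta\le M^{-1/10}$ for large $M$. ∎

## 5. The effective coupling

Where a long loop closes, two strands of the walk are close together and repel each other. This reduces the weight of the loop. We do not calculate the reduction. We show that the same factor appears in the leading term and in all the errors.

### 5.1. The weight of an intersection

A *marked path* is a path with a distinguished time $s$. Its *window* is its piece during $[s-10\tau,s+10\tau]$. For two marked paths let
$$V\big((\alpha,s),(\beta,t)\big)=\exp\Big(-2g\iint_{-10\tau\le a'\le a\le10\tau}1_{\alpha(s+a)-\alpha(s)=\beta(t+a')-\beta(t)}\,da\,da'\Big),$$
where the integral is restricted to times at which the paths are defined. For one path with two marks write $V_{s,t}=V((X,s),(X,t))$. If $t-s=\sigma\ge M\tau$, then the pairs of times in this integral are more than $\tau$ and at most $\sigma$ apart. Hence
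$$1_{X_s=X_t}U^\sigma\le1_{X_s=X_t}V_{s,t}\,U^\tau.\tag{5.1}$$

Call a function $F\ge0$ of marked paths *decreasing* if its value cannot go down when the path is replaced by a piece containing the mark. The function $V$ is decreasing in each argument.

For a marked path of duration $T$ put $Y=|X_s|+|X_T-X_s|$. Define measures on marked paths by
$$m_s[F]=\sum_{b,b'\in\{H,1/z_\tau\}}\pi_{3\tau}^{b,b'}\big[F(X,s)e^{Y/R_{3\tau}}\big]\quad(0\le s\le3\tau),\qquad m=\frac1{3\tau}\int_0^{3\tau}m_s\,ds .$$
Let $w$ be the measure $(U^\infty/U^\tau)\,\pi_{20\tau}^{h,h}$, with the mark at the midpoint. The two numbers that matter are
$$v=(w\otimes w)[V],\qquad\bar v=(m\otimes m)[V].$$
For marks near an end, set $\bar v(s)=(m_s\otimes m)[V]$ if $s<3\tau$, and $\bar v(s)=\bar v$ otherwise. Then $\int_0^{3\tau}\bar v(s)\,ds=3\tau\bar v$.

**Lemma 5.1.** *If $F$ is decreasing, $T\ge12\tau$ and $3\tau\le s\le T-3\tau$, then*
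$$\pi_T^{b,b'}\big[F(X,s)e^{2Y/R_T}\big]\le Cm[F].$$
*For $s<3\tau$ the bound holds with $m_s$ in place of $m$, and for $s>T-3\tau$ with $m_{s-T+3\tau}$.*

*Proof.* Take as a bead an interval of length $3\tau$ that contains $s$ and leaves, on each side, either nothing or at least $2\tau$. Cut each nonempty side into a link and an end bead, and integrate these out using (3.7). Since $F$ is decreasing and $2/R_T\le1/R_{3\tau}$, the result is at most $Cm_a[F]$, where $a$ is the position of the mark within the bead.

Near an end of $[0,T]$, use the bead at that end. Otherwise $a$ can be chosen freely in $[0,\tau]$ if $s\le T/2$, and in $[2\tau,3\tau]$ if $s>T/2$. Average over this choice. ∎

In particular $w[F]\le Cm[F]$ for decreasing $F$. With (3.7), this gives $v\le C\min(1,\bar v)$.

### 5.2. Upper bounds for loops

**Lemma 5.2.** *Let $\sigma\ge M\tau$ and $t=s+\sigma\le T-5\tau$, and put $L=1_{X_s=X_t}V_{s,t}$. Then*
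$$\pi_T^{b,b'}\big[L\,e^{2|X_T|/R_T}\big]\le C\bar v(s)R_\sigma^{-d},\tag{5.2}$$
$$\pi_T^{b,b'}\big[L\,1_{X_T=x}\big]\le C\bar v(s)R^{-2d}.\tag{5.3}$$
*Suppose also that $s,T-t\ge\sqrt M\tau$, that $t'-s'>\tau$, and that at least one of $s',t'$ lies outside both windows. Then*
$$\pi_T^{b,b'}\big[L\,1_{X_{s'}=X_{t'}}\big]\le C\bar vR^{-2d}.\tag{5.4}$$

*Proof.* In each case we choose links so that $s$ and $t$ lie in different beads, and enlarge $V$ by restricting its arguments to those beads. A link of length $l$ whose displacement is determined by the constraints contributes $CR_l^{-d}$, by (3.7). We then apply Lemma 5.1 to the two marked beads in turn.

For (5.2), the link is the middle third of $[s,t]$. On the event $X_s=X_t$, $|X_T|$ is at most the sum of the values of $Y$ for the two beads.

For (5.3), the links are $[s+12\tau,s+13\tau]$ and $[t+3\tau,t+4\tau]$.

For (5.4), suppose first that $t'-s'\le3\tau$. Then $[s',t']$ is at distance at least $7\tau$ from both marks. Make it a bead, extended as in the proof of Proposition 4.1, with a link of length $\tau$ on each side that does not reach an end. By (R3), this bead contributes $CR^{-d}$. The other factor $CR^{-d}$ comes from a link in $[s,t]$, which we add at the middle of the loop if there is none yet.

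Now suppose that $t'-s'>3\tau$. Assume that $s'$ is outside the windows, the other case being its mirror image. Take the link $I=[s'+\tau,s'+2\tau]$, which lies in $[s',t']$.

- If $I\subset[s,t]$, take $[s'-2\tau,s'-\tau]$ as a second link. It lies in $[s,t]$ and outside $[s',t']$.
- Otherwise $I$ is disjoint from $[s,t]$. Take a second link of length $\tau$ in the middle third of $[s,t]$, not containing $t'$.

In both cases the two constraints form a triangular system that determines both link displacements. ∎

### 5.3. The leading term

**Lemma 5.3.** *Let $M\tau\le\sigma\le M^3\tau$, $\sqrt M\tau\le s,u\le7\sigma$, $T=s+\sigma+u$ and $|k|\le1/(4R_\sigma)$. Then*
$$Z_\tau^{-1}e^{\mu_\tau T}\,W_T^\sigma\big[1_{X_s=X_{s+\sigma}}e^{k\cdot X_T}\big]=v\,p_{D_\tau\sigma}(0)\,\hat p_{D_\tau(s+u)}(k)+O(M^{-1/2}\bar vR_\sigma^{-d}).$$

*Proof.* Let $t=s+\sigma$, and let $\alpha,\beta$ be the two windows. On the event $X_s=X_t$ we have $U^\sigma/U^\tau=\mathcal Ve^{-J}$, where
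$$\mathcal V=V_{s,t}\,(U^\infty/U^\tau)(\alpha)\,(U^\infty/U^\tau)(\beta)$$
and $J\ge0$ is the contribution of the pairs of times that have a member outside the windows.

Since $1-e^{-J}\le\sqrt J$ and $|k|\le1/R_T$, Cauchy–Schwarz, (5.2) and (5.4) show that dropping $J$ causes an error of at most
$$C(gT^2\bar vR^{-2d})^{1/2}(\bar vR_\sigma^{-d})^{1/2}\le CM^{-4}\bar vR_\sigma^{-d}.$$
Here we used (4.1) and $R_\sigma\le M^{3/2}R$.

It remains to evaluate $\pi_T^{1/z_\tau,1/z_\tau}[\mathcal V1_{X_s=X_t}e^{k\cdot X_T}]$. Fix $\alpha$ and $\beta$, with reference measure $\pi_{20\tau}^{H,H}$ for each, and let $Y,Y'$ be their values of $Y$. On the event $X_s=X_t$ we have $X_T=X_s+(X_T-X_t)$, so the tilt acts only outside the loop. Note that $R|k|\le M^{-1/2}$. There are three kinds of factor.

- By (3.3) and (3.6), the part of the path before $\alpha$ contributes $\hat p_{D_\tau s}(k)f(\alpha^*)+O(M^{-1/2})$. Likewise the part after $\beta$ contributes $\hat p_{D_\tau u}(k)f(\beta)+O(M^{-1/2})$.
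- The link between the windows has a prescribed displacement of size at most $Y+Y'$. By (3.8) and (2.2), it contributes $f(\alpha)f(\beta^*)p_{D_\tau\sigma}(0)+O\big(M^{-1/2}R_\sigma^{-d}(1+(Y+Y')/R)\big)$.
- The tilt on the outer halves of the windows is $1+O(M^{-1/2}e^{(Y+Y')/R_{20\tau}})$.

The product of the leading terms, integrated against $\mathcal V$, is the stated main term. The rest of the integrand is at most $CM^{-1/2}R_\sigma^{-d}Ve^{2(Y+Y')/R_{20\tau}}$, and Lemma 5.1 bounds its integral. ∎

The last lemma of this section bounds the next value of $\bar v$ in terms of the leading coefficient $v$.

**Lemma 5.4.** *Let $\bar v'$ be the value of $\bar v$ for the memory $\sigma=M\tau$, with the data of Proposition 4.1. Then $\bar v'\le Cv+CM^{-1/4}\bar v$.*

*Proof.* Let $m'$ and $V'$ be the analogues of $m$ and $V$ for memory $\sigma$. Then $V'\le V$. It suffices to prove that
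$$m'[F]\le Cw[F]+CM^{-1/4}m[F]\tag{5.5}$$
for decreasing $F$ that depend only on the window of radius $10\tau$. We can then apply (5.5) to each argument of $V$.

By (3.1) and (3.6) for memory $\sigma$,
$$m_s'[F]\le C\sum_{b,b'\in\{H',1/z_\tau\}}\pi_{3\sigma}^{b,b'}\big[(U^\sigma/U^\tau)F(X,s)e^{2Y/R_{3\sigma}}\big].$$
By Lemma 5.1, marks within $\sqrt M\tau$ of an end contribute at most $CM^{-1/2}m[F]$ to the average over $s$.

For any other mark, take the window $\alpha$ as a bead and bound $U^\sigma/U^\tau$ by $(U^\infty/U^\tau)(\alpha)$. Integrate out a link and an end bead of length $\tau$ on each side, using (3.8). This leaves the factor
$$C\big(f(\alpha^*)+M^{-1/4}\big)\big(f(\alpha)+M^{-1/4}\big)\big(1+M^{-1/2}e^{2Y(\alpha)/R_{20\tau}}\big).$$
Its leading term gives $Cw[F]$, and Lemma 5.1 bounds the others by $CM^{-1/4}m[F]$. ∎

## 6. Flow equations

In this section we prove that $Z$ and $D$ grow at the same rate, and deduce that their ratio converges.

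### 6.1. One step

**Proposition 6.1.** *Let $\sigma_1=M\tau$ and $2\sigma_1\le\sigma_2\le M^3\tau$. Set*
$$\lambda=g\sigma_1^2R_{\sigma_1}^{-d}\,\bar v,\qquad a=2gv\int_{\sigma_1}^{\sigma_2}\sigma\,p_{D_\tau\sigma}(0)\,d\sigma,\qquad\delta=M^{-1/50}.$$
*Then $0\le a\le C\lambda\log M$, and*
$$\log\frac{Z_{\sigma_2}}{Z_{\sigma_1}}=a+O(\delta\lambda),\qquad\log\frac{D_{\sigma_2}}{D_{\sigma_1}}=a+O(\delta\lambda),\qquad|\mu_{\sigma_2}-\mu_{\sigma_1}|\le\frac{C\lambda}{\sigma_1}.\tag{6.1}$$

*Proof.* Let $\epsilon=M^{-1/40}$. Since $d\ge4$,
$$g\bar v\int_{\sigma_1}^{\sigma_2}\sigma R_\sigma^{-d}\,d\sigma\le C\lambda\log M.\tag{6.2}$$
This gives the bound on $a$.

Fix $\sigma\in[\sigma_1,\sigma_2]$ and $|k|\le1/(4R_\sigma)$. For $T=s+\sigma+u$ define
$$\rho(s,u)=z_\sigma(k)^{-2}e^{T\mu_\sigma(k)}\,W_T^\sigma\big[1_{X_s=X_{s+\sigma}}e^{k\cdot X_T}\big].$$
This is symmetric in $s,u$. By Proposition 4.1 and (3.1), for $t\le15\sigma$,
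$$z_\sigma(k)=z_\tau(1+O(\epsilon)),\qquad e^{t\mu_\sigma(k)}=e^{t\mu_\tau}\,\hat p_{D_\tau t}(k)^{-1}(1+O(\epsilon)).\tag{6.3}$$

For $u\ge7\sigma$, apply (3.3) with memory $\sigma$ to the last $u-\sigma$ units of time. If $s\ge7\sigma$, apply it also to the first $s-\sigma$ units. The remaining path has length at most $9\sigma$ and contains the loop. Its weight is bounded by (5.1), (5.2) and (6.3). It follows that the limits $\rho(s,\infty)$ and $\rho_\sigma(k):=\rho(\infty,\infty)$ exist, that $\rho_\sigma$ is analytic, and that for $0\le s\le\infty$ and $u\ge7\sigma$,
$$|\rho(s,\infty)|\le C\bar v(s)R_\sigma^{-d},\qquad|\rho(s,u)-\rho(s,\infty)|\le C\epsilon e^{-u/\sigma}\bar v(s)R_\sigma^{-d}.\tag{6.4}$$
Lemma 5.3, (6.3), (6.4) and symmetry now give, for $\sqrt M\tau\le s\le\infty$,
$$\rho(s,\infty)=v\,p_{D_\tau\sigma}(0)\,e^{-D_\tau\sigma\phi(k)}+O(\epsilon\bar vR_\sigma^{-d}).\tag{6.5}$$
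Use (6.4) for $s\le\sqrt M\tau$ and for $s\ge7\sigma$, and (6.5) in between. This yields
$$\int_0^\infty|\rho(s,\infty)-\rho_\sigma(k)|\,ds\le C\epsilon\sigma\bar vR_\sigma^{-d}.$$
Therefore, as $T\to\infty$, uniformly in $\sigma$,
$$\int_0^{T-\sigma}\rho(s,T-\sigma-s)\,ds=(T-\sigma)\rho_\sigma(k)+O(\epsilon\sigma\bar vR_\sigma^{-d})+o(1).$$

For small real $k$, (2.1) and (3.2) show that the left-hand side, multiplied by $2g(1+O(e^{-T/\sigma}))$, equals $-\partial_\sigma\log W_T^\sigma[e^{k\cdot X_T}]$. Integrate over $\sigma$, and use (3.2) at $\sigma_1$ and $\sigma_2$. Comparing first the terms of order $T$ and then those of order $1$, we get
$$\mu_{\sigma_2}(k)-\mu_{\sigma_1}(k)=2g\int_{\sigma_1}^{\sigma_2}\rho_\sigma(k)\,d\sigma,\qquad\log\frac{Z_{\sigma_2}}{Z_{\sigma_1}}=2g\int_{\sigma_1}^{\sigma_2}\sigma\big(\rho_\sigma(0)+O(\epsilon\bar vR_\sigma^{-d})\big)\,d\sigma .$$
By (6.5) and (6.2), these give the claims about $\mu$ and $Z$, since $\epsilon\log M\le C\delta$.

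Finally, Cauchy's estimate applied to (6.5) gives
$$-\Delta_k\rho_\sigma(0)=D_\tau\sigma\big(v\,p_{D_\tau\sigma}(0)+O(\epsilon\bar vR_\sigma^{-d})\big).$$
Hence $D_{\sigma_2}-D_{\sigma_1}=D_\tau(a+O(\delta\lambda))$. Both $D_{\sigma_1}$ and $D_{\sigma_2}$ equal $D_\tau(1+O(\epsilon))$, so the claim about $D$ follows. ∎

### 6.2. The global flow

Start from $\tau_0=1$ and set $\tau_{j+1}=M_j\tau_j$, taking the data for $\tau_{j+1}$ from Proposition 4.1. A subscript $j$ now denotes a quantity belonging to the memory $\tau_j$. Thus $M_j=(D_j^2/g)^{1/(5d)}$, and $\lambda_j,a_j,\delta_j$ are as in Proposition 6.1 with $\sigma_1=\tau_{j+1}$ and $\sigma_2=\tau_{j+2}$.

**Proposition 6.2.** *If $g$ is small enough, then every $\tau_j$ is defined and $\epsilon_0$-regular, and $D_j\ge\frac12$. Moreover, there are $K\in(0,\infty)$ and $\mu_\infty\in\mathbb R$ such that*
$$Z_j/D_j\to K,\qquad D_{j+1}/D_j\to1,\qquad M_j^{2d}\lambda_j\to0,\qquad\tau_{j+2}(\mu_\infty-\mu_j)\to0 .$$

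*Proof.* For small $g$, $\tau_0$ is $\epsilon_0$-regular, $D_0$ and $D_1$ are close to $1$, and $\bar v_0\le C$.

Suppose that $D_0,\dots,D_n\ge\frac12$. For $j\le n$ we then have $M_j\ge(4g)^{-1/(5d)}\ge M_*$, so Proposition 4.1 applies. It shows that $\tau_{j+1}$ is $\epsilon_0$-regular and that $D_{j+1}/D_j$ is close to $1$. In particular $\frac12\le M_{j+1}/M_j\le2$, so Proposition 6.1 applies too. Lemma 5.4 and $v_j\le C$ show that $\bar v_j\le C$. By (4.1), $\lambda_j\le CM_j^{-5d}$.

Let $\omega_j=g\tau_{j+1}^2(D_j\tau_{j+1})^{-d/2}$, so that $\lambda_j=\omega_j\bar v_j$. Then $a_j\ge c\,\omega_jv_j$, and $\omega_{j+1}\le C\omega_j$ because $d\ge4$. Lemma 5.4 therefore gives $\lambda_{j+1}\le C(a_j+\delta_j\lambda_j)$. By (6.1),
$$\log(D_{j+2}/D_{j+1})\ge c\lambda_{j+1}-C\delta_j\lambda_j .$$
Sum this over $j<n$. Since $\lambda_0$ and all the $\delta_j$ are small when $g$ is small, we obtain, with a smaller $c$,
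$$D_{n+1}\ge\tfrac12\exp\Big(c\sum_{j\le n}\lambda_j\Big).\tag{6.6}$$
This closes the induction.

Let $\Sigma_j=\sum_{i<j}\lambda_i$. By (6.6), $\delta_j\le Ce^{-c\Sigma_j}$. Since $\lambda_j\le1$,
$$\sum_j\delta_j\lambda_j\le C\sum_j\lambda_je^{-c\Sigma_j}\le C\int_0^\infty e^{-cy}\,dy<\infty .$$
By (6.1), $\log(Z_j/D_j)$ converges.

Next, $\lambda_j\le C\delta_j$, so $\sum_j\lambda_j^2<\infty$. Hence $M_j^{2d}\lambda_j\le C\lambda_j^{3/5}\to0$, and (6.1) gives $D_{j+1}/D_j\to1$. Finally, $\tau_{j+1}\ge2\tau_j$ and (6.1) show that $\mu_j$ has a limit $\mu_\infty$, with
$$\tau_{j+2}|\mu_\infty-\mu_j|\le C\sum_{i\ge j}2^{j-i}M_{i-1}^2\lambda_{i-1}\to0 .\qquad∎$$

## 7. Decay of the two-point function

It remains to remove the memory and integrate over time. Fix $g$ as in Proposition 6.2. Constants may now depend on $g$.

Let $D(T)=D_j$ for $3\tau_j\le T<3\tau_{j+1}$, and $D(T)=D_0$ for $T<3$. Put
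$$\ell(T)=\sqrt{D(T)\max(T,1)},\qquad\tilde c_T=e^{\mu_\infty T}c_T .$$
Since $D_{j+1}/D_j\to1$ and $\tau_{j+1}\ge2\tau_j$, we have $D(yT)/D(T)\to1$ for each $y>0$, and
$$D(T')/D(T)\le C\max(T'/T,\,T/T')^{1/10}\qquad(T,T'\ge1).\tag{7.1}$$

For $3\tau_j\le T<3\tau_{j+1}$, use $c_T\le c_T^{\tau_j}$, cut off two end beads of length $\tau_j$, and apply (3.7) and Proposition 6.2. For $T<3$ use $c_T\le p_T$. This gives
$$\tilde c_T(x)\le CD(T)\,\ell(T)^{-d}e^{-|x|/\ell(T)}\qquad(T\ge0).\tag{7.2}$$

**Proposition 7.1.** *For each $\gamma>0$,*
$$\lim_{T\to\infty}\ \sup_{|x|\ge\gamma\ell(T)}\ \ell(T)^d\,\Big|\frac{\tilde c_T(x)}{KD(T)}-p_{D(T)T}(x)\Big|=0 .$$

*Proof.* Fix a large $N$, choose $j$ with $N\tau_{j+1}\le T<N\tau_{j+2}$, and let $t_0=10\tau_j$. As $T\to\infty$, Proposition 6.2 shows that $D_j,D_{j+1}\sim D(T)$ and $Z_j,Z_{j+1}\sim KD(T)$. It also shows that $(\mu_\infty-\mu_j)T$ and $(\mu_\infty-\mu_{j+1})T$ tend to $0$. Write
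$$c_T=c_T^{\tau_{j+1}}-\big(c_T^{\tau_{j+1}}-c_T^{T-t_0}\big)-\big(c_T^{T-t_0}-c_T\big),$$
and multiply each term by $\ell(T)^de^{\mu_\infty T}/(KD(T))$.

By (3.9) and (2.2), the first term becomes $\ell(T)^dp_{D(T)T}(x)+O(N^{-1/2})+o(1)$.

Express the second term by (2.1). Each loop that occurs leaves a time of at least $5\tau_j$ before or after it, and by reversal we may assume the latter. By (5.1) and (5.3) with $\tau=\tau_j$, the contribution is at most
$$CgT^2\bar v_j(D_j\tau_j)^{-d}(D_jT)^{d/2}\le C_N\lambda_jM_j^{2+3d/2}\le C_N\lambda_jM_j^{2d}\to0 .$$

In the third term, use (2.1) and drop the interactions between the loop, the path before it and the path after it:
$$e^{\mu_\infty T}\big(c_T^{T-t_0}-c_T\big)(x)\le2g\iint_{s+u\le t_0}\tilde c_{T-s-u}(0)\,(\tilde c_s*\tilde c_u)(x)\,ds\,du .$$
By (7.2), $(\tilde c_s*\tilde c_u)(x)\le CD(s)D(u)|x|^{-d}$ and $\tilde c_{T-s-u}(0)\le CD(T)\ell(T)^{-d}$. By (7.1), $\int_0^{t_0}D(s)\,ds\le C\ell(T)^2(t_0/T)^{9/10}$. The contribution of the third term is therefore at most
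$$C\ell(T)^4|x|^{-d}(t_0/T)^{9/5}\le C\gamma^{-d}/N .$$
Let $T\to\infty$ and then $N\to\infty$. ∎

*Proof of Theorem 1.1.* By (7.2) and Proposition 7.1, $\sum_x\tilde c_T(x)$ lies between two positive multiples of $D(T)$ for large $T$. In view of (7.1), this shows that $\nu_c=-\mu_\infty$. Hence $G_{g,\nu_c}(x)=\int_0^\infty\tilde c_T(x)\,dT$. Times $T\le1$ contribute an amount that is exponentially small in $|x|$.

Let $T_x=\inf\{T:\ell(T)\ge|x|\}$. The ratios across the jumps of $\ell$ tend to $1$, so $D(T_x)T_x\sim|x|^2$. Substituting $T=yT_x$ gives
$$|x|^{d-2}G_{g,\nu_c}(x)=\int_{1/T_x}^\infty|x|^{d-2}T_x\,\tilde c_{yT_x}(x)\,dy+o(1).$$
By Proposition 7.1 and the local limit theorem, the integrand tends to $K(d/2\pi y)^{d/2}e^{-d/2y}$ for each $y>0$.

By (7.2), the integrand is at most
$$C\,\frac{D(yT_x)}{D(T_x)}\,\zeta^{-d}e^{-1/\zeta},\qquad\zeta=\frac{\ell(yT_x)}{|x|}.$$
For $y\ge1$, (7.1) gives $\zeta^2\ge cy^{9/10}$, so this is at most $Cy^{-17/10}$. For $y\le1$, (7.1) gives $\zeta^2\le Cy^{9/10}$, and $\zeta^{-d}e^{-1/\zeta}\le C\zeta$, so it is bounded. By dominated convergence,
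$$\lim_{|x|\to\infty}|x|^{d-2}G_{g,\nu_c}(x)=K\int_0^\infty\Big(\frac d{2\pi y}\Big)^{d/2}e^{-d/2y}\,dy=K\,\frac{d\,\Gamma(d/2-1)}{2\pi^{d/2}} .$$
This limit is the constant $c_g$, and it is positive and finite. ∎
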